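\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathscr H}
\newcommand{\dH}{d_{\mathscr H}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\sW}{\mathsf W}
\newcommand{\sB}{\mathsf B}
\newcommand{\cyc}{\mathfrak c}
\newcommand{\gff}{\bm h}
\newcommand{\Gab}{\bm\Gamma}
\newcommand{\omb}{\bm\omega}
\newcommand{\mub}{\bm\mu}
\newcommand{\nub}{\bm\nu}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\Bol}{Bol}
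\DeclareMathOperator{\Cdy}{Cdy}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\imp}{imp}

\begin{document}
\title{Dynamical and near-critical percolation on triangulations:\\ the scaling limit without cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bernardi, Holden and Sun proved that the main observables of critical site-percolation on a random triangulation converge to their counterparts for $\CLE_6$ on $\sqrt{8/3}$-Liouville quantum gravity. We extend this theorem from a single coloring to the whole dynamics. When every vertex of a Cardy-embedded Boltzmann triangulation is resampled at rate $n^{-1/4}$, the coloring converges to Liouville dynamical percolation, and all the observables converge jointly at any finite set of times. We also obtain the scaling limit in the whole near-critical window $p=\frac12+\lambda n^{-1/4}$. Both limits are quenched, and both were conjectured by Garban, Holden, Sep\'ulveda and Sun. Convergence was previously known only for a modified dynamics, in which vertices that are not macroscopically pivotal are frozen.
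\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We consider site-percolation on a large random triangulation, and let the colors of the vertices evolve in time. For one critical coloring the scaling limit is well understood. Bernardi, Holden and Sun \cite{BHS} described it in terms of Liouville quantum gravity (LQG) and the conformal loop ensemble $\CLE_6$. By later work \cite{GHS,HS}, their result holds under a discrete conformal embedding.

One of the observables of \cite{BHS} is the counting measure on macroscopic pivotal points. A map of size $n$ has about $n^{1/4}$ of these, so the natural rate at which to resample a vertex is $n^{-1/4}$. At this rate about $n^{3/4}$ vertices change color per unit of time, and only a bounded number of them are pivotal at a given macroscopic scale. In this paper we prove that the other changes, taken together, have no macroscopic effect. This gives the scaling limits of dynamical and of near-critical percolation.

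We introduce the discrete and continuum objects in Sections~\ref{sec:intro-discrete} and~\ref{sec:intro-cont}, and state the results in Section~\ref{sec:intro-result}.

\subsection{Site-percolation on triangulations and its dynamics}\label{sec:intro-discrete}

A \emph{polygon of perimeter $m$} is a rooted loopless triangulation $P$ with a simple boundary of length $m$; multiple edges are allowed. We write $|P|$ for its number of inner vertices. The \emph{Boltzmann law} $\Bol(m)$ gives each such polygon a probability proportional to $(2/27)^{|P|}$.

Fix integers $\ell_n\sim\sqrt{3n}$ and let $M_n$ have law $\Bol(\ell_n)$. We mark two uniform boundary edges besides the root, and map $M_n$ to a closed equilateral triangle $\overline\Delta$ by the \emph{Cardy embedding} $\Cdy_n$ of \cite{HS}. After moving the vertices by $o(1)$, we may assume that $M_n$ is drawn in $\overline\Delta$ without crossings (Appendix~\ref{app}).

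A \emph{coloring} makes each inner vertex black or white. The boundary vertices are always black. Let $\sigma_n$ be a uniform coloring of $M_n$, that is, a critical percolation. Give each inner vertex an independent Poisson clock of rate $n^{-1/4}$, and give each ring an independent uniform mark $u\in[0,1]$. For $q\in[0,1]$, the process $(\sigma_n^q(t))_{t\ge0}$ starts from $\sigma_n$. When a clock rings, its vertex becomes white if $u\le q$ and black otherwise. The case $q=1/2$ is \emph{dynamical percolation}. The cases $q=1$ and $q=0$ are the two halves of the monotone coupling of \emph{near-critical percolation}.

A coloring $\sigma$ has an ensemble $\Gamma(\sigma)$ of interface loops. It also has a \emph{quad-crossing configuration} $\omega(\sigma)$, the set of topological rectangles crossed by white. This is an element of the compact metric space $(\HH,\dH)$ of Schramm and Smirnov \cite{SS}. We set $\omega^q_n(t)=\omega(\sigma^q_n(t))$. Finally, we denote by $\cO_n(\sigma)$ the list of the five observables of \cite[Theorem 1.1]{BHS}:
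\begin{itemize}\itemsep0pt
\item the measure $\mu_n$ giving mass $(2n)^{-1}$ to each vertex;
\item the loops, ranked by enclosed area and parametrized by $n^{-3/4}$ times their length;
\item the finite marginals of the exploration tree, with the same parametrization;
\item the space-filling exploration;
\item for rational $\eps>0$, the measure $\nu_{n,\eps}$ giving mass $n^{-1/4}$ to each $\eps$-pivotal vertex.
\end{itemize}
As targets for the exploration tree we take the edges which the space-filling exploration visits at rational fractions of its duration.

\subsection{$\CLE_6$ on $\sqrt{8/3}$-LQG and Liouville dynamical percolation}\label{sec:intro-cont}

Let $\gff$ be the field of a $\sqrt{8/3}$-LQG disk of unit boundary length, embedded in $\Delta$ as in \cite{HS}. Let $\Gab$ be an independent $\CLE_6$. The pair determines a list $\cO(\gff,\Gab)$ made of the area measure $\mub$, the loops with their quantum natural parametrization, the branching $\SLE_6$, the space-filling $\SLE_6$, and the pivotal measures $\nub_\eps$; see \cite[Section 7]{BHS}. We normalize these objects so that they are the limits of the discrete ones.

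As $\eps\to0$, the measures $\nub_\eps$ increase to an infinite measure $\nub$ carried by the points that $\Gab$ visits twice. Such a point has a color, and changing it splits a loop or merges two loops. The continuum process $\omb^q$ is obtained by recoloring these points at the atoms of a Poisson process of intensity $\nub\otimes dt\otimes du$. There are infinitely many atoms in every time interval, so a limit is needed; see Section~\ref{sec:conv}.

Up to a constant time change, $\omb^{1/2}$ is the \emph{Liouville dynamical percolation} with parameter $1/\sqrt6$ of Garban, Holden, Sep\'ulveda and Sun \cite{GHSS}, and $(\omb^0,\omb^1)$ is their Liouville near-critical percolation. For each $t$, the configuration $\omb^{1/2}(t)$ determines a $\CLE_6$, which we denote by $\Gab(t)$.

\subsection{Scaling limit of the dynamics}\label{sec:intro-result}

The following is our main result. A more precise version is Theorem~\ref{thm:precise}.

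\begin{theorem}\label{thm:main}
Under the Cardy embedding, the following convergences in law hold jointly, and jointly with the convergence of $M_n$ as a metric measure space.
\begin{itemize}\itemsep0pt
\item[(i)] For every $q\in[0,1]$, the process $\omega_n^q$ converges to $\omb^q$ for the Skorokhod topology on $\HH$-valued paths. The convergence is quenched: the conditional law of $\omega^q_n$ given $M_n$ converges to the conditional law of $\omb^q$ given $\gff$.
\item[(ii)] For all $t_1,\dots,t_k\ge0$, the observables $\big(\cO_n(\sigma^{1/2}_n(t_i))\big)_{i\le k}$ converge to $\big(\cO(\gff,\Gab(t_i))\big)_{i\le k}$.
\end{itemize}
\end{theorem}

It follows that $n^{-1/4}$ is the exact scale of both noise sensitivity and the critical window.

\begin{corollary}\label{cor:window}
\begin{itemize}\itemsep0pt
\item[(i)] The pair $(\omega_n^{1/2}(0),\omega_n^{1/2}(t_n))$ converges in law to two equal configurations if $t_n\to0$, and to two independent configurations if $t_n\to\infty$.
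\item[(ii)] Color the inner vertices of $M_n$ white independently with probability $p_n$, and assume that $n^{1/4}(p_n-\frac12)\to\lambda\in[-\infty,\infty]$. For finite $\lambda$, the quad-crossing configuration converges in law to $\omb^1(2\lambda)$ if $\lambda\ge0$, and to $\omb^0(-2\lambda)$ if $\lambda\le0$. For $\lambda=\infty$ (resp.\ $\lambda=-\infty$), it converges to the configuration in which every quad (resp.\ no quad) is crossed.
\end{itemize}
\end{corollary}

Let us compare these statements with earlier work. The case $k=1$ of Theorem~\ref{thm:main}(ii) is the main theorem of \cite{BHS} in its Boltzmann form \cite[Corollary 8.9]{BHS}, where the embedding depends on the coloring. Gwynne, Holden and Sun \cite{GHS} made that convergence joint with the metric. Holden and Sun \cite{HS} extended it to several independent colorings and to the Cardy embedding. We use all of these results.

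The paper \cite{HS} also treats a dynamics with cutoff, in which a ring is ignored unless its vertex is $\eps$-pivotal. It recovers Liouville dynamical percolation by sending first $n\to\infty$ and then $\eps\to0$, and leaves open the convergence of the true dynamics. That convergence, and the convergence of near-critical percolation, are stated as conjectures in \cite[Section 1.2]{GHSS}. Theorem~\ref{thm:main}(i) proves both for the maps of \cite{HS}. More recent papers treat other embeddings \cite{HY,HWWM} and the perimeters along the exploration tree \cite{GKK}, and \cite{MR} discusses the expected limit of one near-critical interface. We know of no earlier scaling limit for a full dynamical or near-critical configuration on a random map.

On the triangular lattice, the cutoff was removed by Garban, Pete and Schramm \cite{GPS13,GPS18}. We follow their general plan: first update the macroscopic pivotal points only, and then prove \emph{stability} under the other updates. Their proof of stability goes back to Kesten \cite{Kes}. It relies on four-arm estimates that hold at every location and every scale. The same is true of the extensions to Liouville clocks \cite{GHSS} and to Voronoi percolation \cite{OAI}. Such estimates are not available on a Cardy-embedded map, and our proof of stability does not use them.

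\subsection{Remaining questions}

As in \cite{GHS,HS}, we work with Boltzmann triangulations of the disk. We do not treat the maps of fixed size or the other topologies of \cite{BHS}. The loops and their parametrizations are shown to converge at fixed times of the stationary dynamics. For $q\neq1/2$, and for the Skorokhod convergence, we only obtain the quad-crossing topology, which is the one used in \cite{GPS18,GHSS}. On the lattice, the near-critical loops were recently treated in \cite{Yao}. We do not address the conjecture of \cite{GHSS} on the minimal spanning tree.

\subsection{Global strategy of the paper}

The paper has a discrete part (Sections~\ref{sec:polygons} and~\ref{sec:loops}) and a convergence part (Sections~\ref{sec:conv} and~\ref{sec:proofs}).

Section~\ref{sec:polygons} contains the main estimate. In a Boltzmann polygon, the colors of a bounded number of the resampled vertices force the outcome of a crossing event, whatever happens at the other resampled vertices. The reason is that the region above the lowest crossing is again a Boltzmann polygon. This turns a four-arm estimate in the bulk into a one-arm estimate at the boundary. Section~\ref{sec:loops} gives deterministic facts about loops, quads and color flips.

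In Section~\ref{sec:conv} we state the known static results and our precise theorem. In Section~\ref{sec:proofs} we first approximate an arbitrary quad by a Boltzmann polygon cut out of $M_n$ by an independent percolation. The estimate then reduces $n^{3/4}$ updates to a bounded number, and these are handled one at a time by a contiguity argument.

We write $C$ for a finite constant whose value may change, and $\sigma^F$ for the coloring $\sigma$ with the colors flipped on the set $F$.

\section{Discrete tools I: crossings of Boltzmann polygons}\label{sec:polygons}

\subsection{Certificates}

Let $A,B$ be disjoint sets of boundary vertices of a polygon. A \emph{white crossing} from $A$ to $B$ is a simple path of inner edges from $A$ to $B$ whose non-endpoint vertices are inner and white. Black crossings are defined in the same way.

A \emph{marked polygon} has four distinguished boundary edges. They divide the boundary vertices into four non-empty arcs, called left, bottom, right and top. By planar duality there is either a white crossing from left to right or a black crossing from bottom to top, and not both. We call this color the \emph{outcome} of the coloring.

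Let $\sigma$ be a coloring and $X$ a set of inner vertices. Borrowing a term from the theory of Boolean functions, we call $S\subset X$ a \emph{certificate} if every coloring which agrees with $\sigma$ on $S$ and outside $X$ has the same outcome as $\sigma$.

For $\delta\in[0,1/2]$, a random pair $(\sigma,X)$ is a \emph{$\delta$-perturbed percolation} if the following holds given the map. The pairs $(\sigma(v),\1_{v\in X})$ are i.i.d.\ with a fixed law, $\P[v\in X]\le\delta$, and $\sigma(v)$ is uniform conditionally on $v\notin X$.

\begin{proposition}\label{prop:cert}
Let $P$ have law $\Bol(m)$, with marks at deterministic positions, and let $(\sigma,X)$ be a $\delta$-perturbed percolation on $P$. Let $N$ be the number of vertices whose flip changes the outcome of $\sigma$. There is a certificate $S$, which is a function of $(P,\sigma,X)$, such that
\[
\E[\#S]\le C\delta(\sqrt m+\delta m).
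\]
Moreover $\E[N^2]\le C(\sqrt m+\delta m)^2$. The constant $C$ is universal.
\end{proposition}

The first bound is of order one when $m\asymp n^{1/2}$ and $\delta\asymp n^{-1/4}$.

\subsection{The lowest crossing}

We recall some enumeration from \cite{AS,Ang}. The number of polygons of perimeter $m+2$ with $k$ inner vertices, and the total weight $W_{m+2}$ of the polygons of perimeter $m+2$, are
\[
\frac{2^{k+1}(2m+1)!\,(2m+3k)!}{m!^2\,k!\,(2m+2k+2)!}
\qquad\text{and}\qquad
W_{m+2}=\frac{(2m)!}{m!\,(m+2)!}\Big(\frac94\Big)^{m+1}.
\]
Thus $g(m):=9^{-m}W_m\asymp m^{-5/2}$. The numbers $p_k=9^{-k}W_{k+1}$, $k\ge1$, satisfy $\sum p_k=1/6$ and $\sum kp_k=1/3$. Under $\Bol(m)$,
\begin{equation}\label{eq:volume}
\E|P|=\tfrac13(m-1)(2m-3),\qquad \P[|P|\ge k]\le Cm^3k^{-3/2}.
\end{equation}
The tail bound follows from the counting formula and $\binom{2m+3k}{k}3^{-k}(2/3)^{2m+2k}\le Ck^{-1/2}$.

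Let $A,B$ be disjoint, non-adjacent arcs of boundary vertices. Choose one of the two remaining arcs and call it the lower one. If there is a crossing of a given color from $A$ to $B$, then there is a lowest one, which we denote by $\pi$. It cuts $P$ into a lower polygon and an upper polygon $P'$. Let $m'$ be the perimeter of $P'$.

\begin{lemma}\label{lem:markov}
Let $P$ have law $\Bol(m)$, and let its inner vertices carry i.i.d.\ labels which determine their colors. Condition on the existence of $\pi$ and on the labeled lower polygon, including $\pi$. Then $P'$ has law $\Bol(m')$, and its inner labels are i.i.d.\ with the original law. Moreover $\E[(m')^2;\ \pi\text{ exists}]\le Cm^2$.
\end{lemma}

\begin{proof}
If a crossing passes strictly below another crossing $\pi$, one of its excursions can be spliced into $\pi$ to give a lower crossing. Hence the property that $\pi$ is lowest depends only on the lower polygon. It is preserved when $P'$ is replaced by any labeled polygon of the same perimeter. Since the weights factorize, this proves the first claim. The second follows from $|P'|\le|P|$ and \eqref{eq:volume}.
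\end{proof}

\subsection{Arms at the boundary}

In this subsection $P$ has law $\Bol(m)$, and its inner vertices are independently black with a common probability at most $\frac12+\delta$. At criticality, the exponent $1/2$ below is the one found in the half-plane by Angel and Curien \cite{AC}. We use the peeling process of \cite{Ang}, as they do.

\begin{lemma}\label{lem:arm}
Let $v$ be a given boundary vertex and let $a\ge1$. The probability that a black crossing joins $v$ to a vertex at distance at least $a$ from $v$ along the boundary is at most $C(a^{-1/2}+\delta)$.
\end{lemma}

\begin{proof}
By monotonicity we may take the probability of black to be $\frac12+\delta$. The event decreases in $a$ and is empty for $a>m/2$. It is therefore enough to bound by $Ca^{-1/2}$ the probability of reaching a distance larger than $a$, for integers $10\le a\le\min(m/8,\delta^{-2})$.

For this proof, color $v$ black and the other boundary vertices white. Fix a boundary edge $e$ opposite to $v$. At each step, reveal the triangle incident to the bicolor edge at the left end of the black boundary arc. If its third vertex is new, reveal its color. Otherwise, keep only the unexplored component containing $e$. Let $(L_j,R_j)$ be the changes, after $j$ steps, in the lengths of the left and right boundary arcs between the current edge and $e$. The black arc disappears at time $\tau=\min\{j:R_j<0\}$. Let $\theta$ be the minimum of $\tau$ and the first time at which $\min(L_j,R_j)\le-a$.

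Suppose that $\min(L_\theta,R_\theta)>-a$. Then $\theta=\tau$ and the boundary of the unexplored polygon is white. A black crossing from $v$ cannot enter this polygon, so it ends within distance $a$ of $v$. It remains to bound the probability that $\min(L_\theta,R_\theta)\le-a$.

The possible steps $(1,0)$, $(0,1)$, $(-k,0)$, $(0,-k)$ have respective probabilities
\begin{equation}\label{eq:steps}
\tfrac23(\tfrac12-\delta),\qquad \tfrac23(\tfrac12+\delta),\qquad p_k,\qquad p_k,
\end{equation}
each multiplied by $g(\text{new perimeter})/g(\text{old perimeter})$. These ratios telescope. At time $\theta$, one of the two arcs still has at least $m/2-2-a\ge m/4$ edges, so the product of the ratios is at most $C$. We may therefore assume that $(L,R)$ has independent steps with law \eqref{eq:steps}.

The steps of $R$ are at most $1$. The ballot theorem gives
\[
\tfrac13\,\P[\tau>j]\le\P[R_1>0,\dots,R_{j+1}>0]=\frac{\E[R_{j+1}^+]}{j+1}\le C\big((j+1)^{-1/3}+\delta\big).
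\]
For the last inequality, note that the drift is $2\delta/3$, that the jumps larger than $j^{2/3}$ have expected total size $O(j^{2/3})$, and that the other jumps have total variance $O(j^{4/3})$. Set $\rho=\min(\tau,\lceil a^{3/2}\rceil)$. Since $\delta\le a^{-1/2}$, we obtain
\[
\P[\rho<\tau]\le Ca^{-1/2},\qquad \E[\rho]\le Ca.
\]

Now consider either coordinate up to time $\rho$. It has a step below $-a$ with probability at most $Ca^{-3/2}\E[\rho]$. Once such steps are removed, each step has mean $O(a^{-1/2})$ and variance $O(a^{1/2})$. By Markov's inequality, the accumulated drift reaches size $a/2$ with probability at most $Ca^{-3/2}\E[\rho]$. By Doob's inequality, the same bound holds for the martingale part. Each of these bounds is at most $Ca^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:contacts}
Let $A,B$ be disjoint, non-adjacent arcs of boundary vertices, with $\#A=s$. Let $Y$ be the number of vertices of $A$ joined to $B$ by a black crossing. Then $\E[Y^2]\le C(\sqrt s+\delta s)^2$.
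\end{lemma}

\begin{proof}
Consider any arc of at most $s$ vertices, in a Boltzmann polygon of any perimeter. By summing Lemma~\ref{lem:arm}, the expected number of its vertices joined to the rest of the boundary by a black crossing is at most $b:=C(\sqrt s+\delta s)$. In particular $\E[Y]\le b$.

Order $A$ from left to right. Given that $u\in A$ is joined to $B$, reveal the leftmost black crossing from $u$ to $B$. By Lemma~\ref{lem:markov}, the polygon on its right is Boltzmann, with fresh colors. Let $A'$ be the part of $A$ strictly to the right of $u$. A vertex of $A'$ which is joined to $B$ is also joined, within that polygon, to a boundary vertex outside $A'$. Hence $\E[Y^2]\le(1+2b)\E[Y]$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cert}}

The hypotheses are symmetric in the two colors, so we may work on the event that the outcome is white. Let $\pi$ be the lowest white crossing from left to right, and let $A$ be the set of its non-endpoint vertices. Call a vertex \emph{dark} if it is black or belongs to $X$. This has probability at most $\frac12+\delta$. Let $D$ be the set of vertices of $A$ joined to the top arc by a dark crossing of the upper polygon. Lemmas~\ref{lem:markov} and~\ref{lem:contacts} give
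\[
\E[(\#D)^2]\le C\,\E\big[(\sqrt{m'}+\delta m')^2\big]\le C(\sqrt m+\delta m)^2.
\]
A vertex whose flip changes the outcome lies in $A$ and is joined to the top by a black crossing. It therefore lies in $D$, which gives the bound on $N$.

Set $S=D\cap X$. Let $\sigma'$ agree with $\sigma$ on $S$ and outside $X$, and suppose that $\sigma'$ has a black crossing from top to bottom. Let $v$ be the first vertex of $\pi$ on it. Then $v\in A$, and $v\in X$ because its color has changed. The inner vertices before $v$ are dark, so $v\in D$. Thus $v\in S$, a contradiction. Hence $S$ is a certificate.

Finally, the event $\{v\in D\}$ is determined by $P$, $\sigma$ and $X\setminus\{v\}$. Given these, the probability that $v\in X$ is at most $4\delta$, since each color has probability at least $1/4$. Therefore $\E[\#S]\le4\delta\,\E[\#D]$. \qed

\section{Discrete tools II: loops, quads, and pivotal points}\label{sec:loops}

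This section is deterministic. All polygons are drawn in $\overline\Delta$ by a homeomorphism, and the \emph{mesh} is the largest diameter of a face. Each vertex has a \emph{cell} in the barycentric subdivision, and a coloring of the vertices gives a coloring of the cells. A \emph{white path} is a continuous path in the interior of the union of the white cells, and similarly for black. The interfaces are disjoint simple loops. We orient them with white on the left, so that their winding numbers add up to the indicator function of white.

A \emph{loop ensemble} is a countable family of oriented closed curves in $\overline\Delta$, of which only finitely many have diameter above any given positive number. We write $\Gamma_n\to\Gamma$ if the following holds for each $r>0$ and all large $n$. There is a one-to-one matching between some loops of $\Gamma_n$ and some loops of $\Gamma$, which includes all the loops of diameter larger than $r$, and in which matched loops are at uniform distance at most $r$ modulo parametrization.

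We call $\Gamma$ \emph{regular} if its loops have zero Lebesgue measure, and if together they visit each point at most twice. The points visited twice are the \emph{pivotal points} of $\Gamma$.

\subsection{Quads and frames}

A \emph{quad} is a continuous injection $Q:[-1,1]^2\to\Delta$. The set $\omega(\sigma)$ consists of the quads containing a connected compact subset of the white cells which meets their left and right sides. The space $\HH$ of \cite{SS} is compact and metrizable. Its topology is generated by the sets $\{\omega:Q\notin\omega\}$ and $\{\omega:\omega\cap U\neq\emptyset\}$, where $U$ is an open set of quads. We write $\dH(\sigma,\sigma')$ for $\dH(\omega(\sigma),\omega(\sigma'))$.

A \emph{frame} is a continuous injection $[-9,9]^2\to\Delta$. We extend it to a homeomorphism of the plane and use it as a system of coordinates $(x_1,x_2)$. For $s\in[1,9]$, define two sets of colorings:
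\begin{align*}
\sW_s&=\{\text{a white path crosses }[-s,s]\times[s-10,10-s]\text{ from left to right}\},\\
\sB_s&=\{\text{a black path crosses }[s-10,10-s]\times[-s,s]\text{ from bottom to top}\}.
\end{align*}
Two colorings \emph{conflict} on the frame if one is in $\sW_9$ and the other is in $\sB_9$. Note that $\sW_s\cap\sB_{s'}=\emptyset$ when $s+s'\ge10$. Hence two colorings which are both in $\sW_2$, or both in $\sB_2$, do not conflict.

\begin{lemma}\label{lem:frames}
For each $\zeta>0$ there are finitely many frames such that any two colorings with $\dH\ge\zeta$ conflict on one of them. The two colorings may be on different polygons.
\end{lemma}

\begin{proof}
Let $\omega,\omega'\in\HH$ and $Q\in\omega\setminus\omega'$. Extend $Q$ to a homeomorphism of the plane. For $a_2<a_1<1<b_1<b_2$, let $Q_i$ be the quad given by $[-a_i,a_i]\times[-b_i,b_i]$. Since $\omega'$ is a closed set of quads, we can choose these numbers so close to $1$ that $Q_2\notin\omega'$.

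A coloring whose configuration is close enough to $\omega$ crosses a quad near $Q$. It thus has a white path crossing $Q_1$ horizontally. A coloring whose configuration is close enough to $\omega'$ does not cross $Q_2$. It thus has a black path crossing $Q_2$ vertically. After a piecewise linear change of each coordinate, this is a conflict on a frame. We conclude by compactness of $\{\dH\ge\zeta\}\subset\HH^2$.
\end{proof}

For critical percolation, it is known that the limiting loops determine the crossings; see \cite{CN} and \cite[Section 2.3]{GPS13}. We need a deterministic version of this fact.

\begin{lemma}\label{lem:Psi}
If $\Gamma(\sigma_n)$ converges to a regular ensemble $\Gamma$, then $\omega(\sigma_n)$ converges in $\HH$. The limit depends only on $\Gamma$, and we denote it by $\Psi(\Gamma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:frames}, it suffices to rule out two sequences $\sigma_n\in\sW_9$ and $\tilde\sigma_n\in\sB_9$ whose loops both converge to $\Gamma$. We work in the coordinates of the frame. Choose points $x\in(-6,-5)\times(-1,1)$ and $y\in(5,6)\times(-1,1)$ which lie on no loop of $\Gamma$. Choose $r\in(0,1)$ which is not the diameter of a loop of $\Gamma$.

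For large $n$, the loops of diameter larger than $r$ in $\sigma_n$ and $\tilde\sigma_n$ are parametrized by two maps $\gamma,\tilde\gamma$ on the same finite union of circles, with $\|\gamma-\tilde\gamma\|_\infty=o(1)$. Let $w,\tilde w$ be their total winding numbers. Then $w(x)=\tilde w(x)$.

Let $\beta$ be a white path of $\sigma_n$ crossing $[-5,5]\times[-1,1]$ from a point $x'$ on the left to a point $y'$ on the right. Let $\tilde\beta$ be a black path of $\tilde\sigma_n$ in $[-1,1]\times[-9,9]$ which is a crosscut of $U=(-9,9)^2$ from bottom to top. The discarded loops are too small to surround these paths. So $w=1$ on $\beta$ and $\tilde w=0$ on $\tilde\beta$.

Let $\mathbb L$ be the set of parameters which $\tilde\gamma$ maps to the left component of $U\setminus\tilde\beta$. Since $\tilde\gamma$ avoids $\tilde\beta$, the restriction $\tilde\gamma|_{\mathbb L}$ consists of loops and of arcs with endpoints on $\partial U$. Only finitely many of these meet a given compact subset of $U$. Their algebraic intersection number $\iota$ with a path from $x$ to $y$ in $U$ does not depend on the path. Taking a path which meets $\tilde\beta$ once gives $\iota=0-\tilde w(x)$.

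The linear homotopy from $\tilde\gamma$ to $\gamma$ avoids $x$ and $y$, and it keeps the endpoints of the arcs outside $K=[-6,6]\times[-1,1]$. Hence $\iota$ is also the intersection number of $\gamma|_{\mathbb L}$ with any path from $x$ to $y$ in $K$. Take the path made of $[x,x']$, $\beta$ and $[y',y]$. The map $\gamma$ avoids $\beta$. It meets $[x,x']$ only at parameters in $\mathbb L$, and $[y',y]$ only at parameters outside $\mathbb L$. Thus $\iota=1-w(x)$, a contradiction.
\end{proof}

By a diagonal argument, $\Psi$ is continuous on the set of regular ensembles that are limits of colorings. In particular it is measurable.

\subsection{Flipping the color of a vertex}\label{sec:flip}

Let $v$ be an inner vertex, and remove its cell from the loops which meet it. We call the remaining arcs the \emph{strands} at $v$. They do not depend on the color of $v$. The \emph{reach} of a strand is the largest distance from $v$ to one of its points. The \emph{importance} $\imp(v,\sigma)$ is the second largest reach, or $0$ if there are fewer than two strands.

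Let $r$ be larger than the mesh. Then $\imp(v,\sigma)\ge r$ if and only if at least four interface arcs join the cell to $\partial B(v,r)$ within $B(v,r)$. Hence:
\begin{equation}\label{eq:local}
\text{the event }\{\imp(v,\sigma)\ge r\}\text{ depends only on the colors of the vertices in }B(v,2r).
\end{equation}

In the sphere, the strands cut the complement of the cell into Jordan domains, which we call \emph{regions}. Each region has a single color along its boundary, on the inner side. When $v$ is white, the loops meeting the cell are the boundaries of the black regions, and vice versa. So $\Gamma(\sigma)\triangle\Gamma(\sigma^v)$ is the set of boundaries of the regions. Two strands border at most one common region. They border exactly one if no third strand separates them.

\begin{lemma}\label{lem:reroute}
Suppose that the mesh and $\imp(v,\sigma)$ are smaller than $r$. Let $\beta$ be a white or black path of $\sigma$ whose endpoints are more than $2r$ apart. Then $\sigma^v$ has a path of the same color in the $2r$-neighborhood of $\beta$, with endpoints within $2r$ of those of $\beta$.
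\end{lemma}

\begin{proof}
We may assume that $\beta$ and $v$ have the same color, say white, and that $\beta$ meets the cell of $v$. Let $x$ and $y$ be its first and last points in the cell. If the part of $\beta$ before $x$ stays in $B(v,r)$, keep only the part after $y$, and symmetrically. Suppose now that both parts leave the ball. Then $x$ and $y$ lie on loops $\gamma_x$ and $\gamma_y$ of $\sigma^v$.

If $\gamma_x\subset B(v,r)$, then its white side is its outer side, so it encloses the cell. Since a white path joins $y$ to the outside of the ball, $y$ also lies on $\gamma_x$. The same argument applies if $\gamma_y\subset B(v,r)$. In the remaining case, both loops contain the only strand which leaves the ball, so they are equal. In every case an arc of one loop joins $x$ to $y$ inside $B(v,r)$. We replace the middle part of $\beta$ by a path along the white side of this arc.
\end{proof}

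Let $z$ be a pivotal point of a regular ensemble $\Gamma$. The loops of $\Gamma$ contain exactly two excursions from $z$. These either form two loops or are concatenated into one. Switching between the two possibilities gives a regular ensemble $\Gamma^z$. For a finite set $F$ of pivotal points, we define $\Gamma^F$ by switching at each point of $F$; the order is irrelevant. We call $z$ \emph{non-degenerate} if each of the three loops of $\Gamma\triangle\Gamma^z$ has non-zero winding number on some open set.

The next lemma is a deterministic form of a part of \cite[Proposition 8.12]{BHS}.

\begin{lemma}\label{lem:flip}
Suppose that the mesh tends to $0$ and that $\Gamma(\sigma_n)$ converges to a regular ensemble $\Gamma$. Let $v_n\to z$ be vertices with $\liminf\imp(v_n,\sigma_n)>0$. Then the following holds.
\begin{itemize}\itemsep0pt
\item[(i)] The point $z$ is pivotal, $\Gamma(\sigma_n^{v_n})\to\Gamma^z$, and three loops of $\Gamma(\sigma_n)\triangle\Gamma(\sigma_n^{v_n})$ converge to the three loops of $\Gamma\triangle\Gamma^z$.
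\item[(ii)] If $z$ is non-degenerate, then the color of $v_n$ is eventually constant and depends only on $(\Gamma,z)$. We call it the color of $z$.
\item[(iii)] If $F_n$ consists of finitely many such vertices, converging to the distinct points of a set $F$, then $\Gamma(\sigma_n^{F_n})\to\Gamma^F$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Parametrize the loops of $\Gamma$ without intervals of constancy, and the matched loops so that they converge uniformly. Along subsequences, strands with reach bounded below converge to non-trivial arcs of $\Gamma$ from $z$ to $z$. Distinct strands give non-overlapping parameter intervals. There are at least two such strands, and $z$ is visited at most twice. So $z$ is visited exactly twice, two strands converge to the two excursions from $z$, and the largest reach of the other strands tends to $0$.

A strand of small reach cannot separate the two long ones. Therefore one region borders both long strands, two regions of the opposite color border one long strand each, and all other regions have vanishing boundaries. The loops which do not meet the cell are not affected by the flip. This proves (i).

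(ii) In one of the colorings $\sigma_n$ and $\sigma_n^{v_n}$ the long strands lie on different loops, and $\Gamma$ tells us which one. In that coloring, $v_n$ has the color of the common region. This is the color just outside whichever of the two loops encloses less Lebesgue area. Winding numbers converge almost everywhere, so the areas and orientations of the two loops converge. If the limiting areas are equal, then by non-degeneracy the loops are eventually not nested, and either of them may be used.

(iii) By \eqref{eq:local}, we may apply (i) to the vertices one after another.
\end{proof}

\section{Convergence to Liouville dynamical percolation}\label{sec:conv}

\subsection{Scaling limit of the static model}

For a coloring $\sigma$ of $M_n$, the \emph{area} of a loop is the $\mu_n$-mass that it encloses. The \emph{significance} $\sig(v,\sigma)$ is the third largest area of a loop of $\Gamma(\sigma)\triangle\Gamma(\sigma^v)$, or $0$ if there are fewer than three such loops. It does not depend on the color of $v$. The set of \emph{$\eps$-pivotal vertices} is $\cP_\eps(\sigma)=\{v:\sig(v,\sigma)\ge\eps\}$.

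Significance is defined in the same way in the continuum, and $\nub_\eps$ is the restriction of $\nub$ to the $\eps$-pivotal points. We use the following almost sure properties; see \cite[Theorem 2]{CN}, \cite[Sections 7.7 and 7.8]{BHS} and \cite{HS}. The ensemble $\Gab$ is regular and its pivotal points are non-degenerate. The measures $\mub$ and $\nub_\eps$ are finite and have no atoms, and $\mub$ has full support. The LQG metric $\bm d$ induces the Euclidean topology of $\overline\Delta$. We also use that $\mub$ determines $\gff$ \cite{BSS}.

By Lemma~\ref{lem:Psi} and \cite{CN}, $\Psi(\Gab)$ is the quad-crossing limit of critical percolation on the triangular lattice. It determines $\Gab$ almost surely \cite[Section 6]{HS}.

\begin{theorem}[\cite{BHS,GHS,HS}]\label{thm:static}
Let $\sigma_{n,1}=\sigma_n,\sigma_{n,2},\dots$ be conditionally independent critical percolations on $M_n$. Let $\Gab_1=\Gab,\Gab_2,\dots$ be independent $\CLE_6$'s, independent of $\gff$. There is a coupling in which (S1)--(S3) hold almost surely.
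\begin{itemize}\itemsep0pt
\item[(S1)] Under $\Cdy_n$, the measure $\mu_n$ converges to $\mub$, and the boundary of $M_n$ converges to $\partial\Delta$ as a curve. The graph distance $d_n$, rescaled by a constant times $n^{-1/4}$, satisfies
\[\max_{u,v}|d_n(u,v)-\bm d(\Cdy_n(u),\Cdy_n(v))|\to0.\]
\item[(S2)] $\Gamma(\sigma_{n,i})\to\Gab_i$ for all $i$.
\item[(S3)] $\cO_n(\sigma_{n,i})\to\cO(\gff,\Gab_i)$ for all $i$. In particular $\nu_{n,\eps}\to\nub_\eps$ for all rational $\eps>0$.
\end{itemize}
Moreover, the following holds for each $\eps>0$.
\begin{itemize}
\item[(S4)] Let $v_n$ be a uniform element of $\cP_\eps(\sigma_n)$, when this set is non-empty. Then $n^{-1/4}\#\cP_\eps(\sigma_n^{v_n})$ is tight.
\end{itemize}
\end{theorem}

Items (S1) and (S2) are \cite[Theorems 1.3 and 1.6, and Section 4]{HS}. Items (S3) and (S4) come from \cite[Theorem 8.7, Corollary 8.9 and Proposition 8.12]{BHS}. They transfer to the present embedding by \cite[Theorems 1.2 and 1.3]{GHS}; for the pivotal measures this is done in \cite[Propositions 6.3 and 6.4]{GHS}. The matching in (S2) can be taken one-to-one for the following reason. A discrete loop close to a given loop of $\Gab_i$ has macroscopic area, and by (S3) the $j$th largest discrete loop converges to the $j$th largest loop of $\Gab_i$.

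We also need the convergence of the boundary curve of a Boltzmann polygon \cite{AHS}, in the following form.
\begin{itemize}
\item[(S5)] Cut the boundary of a sample of $\Bol(m)$ into $k$ arcs of nearly equal lengths. Their largest graph diameter, divided by $\sqrt m$, tends to $0$ in probability as $m\to\infty$ and then $k\to\infty$.
\end{itemize}

From now on $M_n$ is drawn as in Lemma~\ref{lem:drawing}. The mesh then tends to $0$, and Theorem~\ref{thm:static} holds for this drawing.

\subsection{Scaling limit of the dynamics}\label{sec:precise}

Given $(\gff,\Gab)$, let $\Pi$ be a Poisson process on $\overline\Delta\times[0,\infty)\times[0,1]$ with intensity $\nub\otimes dt\otimes du$. Its atoms have distinct locations. Let $\Pi(t)$ be the set of atoms with time at most $t$. Let $\Pi_\eps(t)$ be the finite subset of those located at $\eps$-pivotal points of $\Gab$.

For a finite set $F\subset\Pi(t)$, we define an ensemble $\Gab^q(t;F)$ as follows. An atom $(z,s,u)\in F$ prescribes the color white if $u\le q$, and black otherwise. We switch $\Gab$ at those $z$ whose prescribed color differs from their color in $\Gab$. We say that random finite sets $F_k\subset\Pi(t)$ \emph{exhaust} $\Pi(t)$ if $\P[F_k\supset\Pi_\eps(t)]\to1$ for every $\eps>0$.

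Given $(M_n,\sigma_n)$, the rings at vertices of $\cP_\eps(\sigma_n)$ form a Poisson process with intensity $\nu_{n,\eps}\otimes dt\otimes du$. By (S3), we can extend the coupling of Theorem~\ref{thm:static} so that, for all rational $\eps$, these rings converge almost surely to the atoms of $\Pi$ at $\eps$-pivotal points. We do the same for each $\sigma_{n,i}$, with independent clocks.

\begin{theorem}\label{thm:precise}
In the coupling above, the following holds for every $q\in[0,1]$.
\begin{itemize}\itemsep0pt
\item[(i)] For every $t\ge0$, the limit $\omb^q(t)=\lim_k\Psi(\Gab^q(t;F_k))$ exists in probability. It is the same for all sequences $(F_k)$ which exhaust $\Pi(t)$.
\item[(ii)] The process $\omb^q$ is continuous in probability and has a c\`adl\`ag version. We have $\omega^q_n\to\omb^q$ in probability, both at each fixed time and for the Skorokhod topology.
\item[(iii)] For every bounded continuous function $f$ of the path, $\E[f(\omega_n^q)\mid M_n]\to\E[f(\omb^q)\mid\gff]$ in probability.
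\item[(iv)] For every $t\ge0$ we have $\omb^{1/2}(t)=\Psi(\Gab(t))$, where $\Gab(t)$ is a $\CLE_6$ independent of $\gff$. Moreover $\Gamma(\sigma_n^{1/2}(t))\to\Gab(t)$ and $\cO_n(\sigma_n^{1/2}(t))\to\cO(\gff,\Gab(t))$ in probability.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:main} follows, since convergences in probability hold jointly. We identify $\omb^q$ with the processes of \cite{GHSS} in Section~\ref{sec:identify}.

\section{Proofs of the scaling limit results}\label{sec:proofs}

\subsection{Test polygons}

To use Proposition~\ref{prop:cert} in a given frame, we need a polygon inside $M_n$ which has the right shape and whose law is dominated by Boltzmann laws.

\begin{proposition}\label{prop:test}
Fix a frame and $\alpha>0$. There is a constant $K$ such that the following holds for all large $n$. Using $M_n$ and auxiliary randomness, one can define an event $G$ with $\P[G]\ge1-\alpha$ and, on $G$, a marked polygon $P\subset M_n$ with the following two properties.
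\begin{itemize}\itemsep0pt
\item[(i)] Every coloring of $M_n$ whose outcome in $P$ is white (resp.\ black) belongs to $\sW_3$ (resp.\ $\sB_3$).
\item[(ii)] For every function $f\ge0$ of a marked polygon, $\E[f(P)\1_G]\le K\sup\E[f(P^*)]$. The supremum is over Boltzmann polygons $P^*$ with perimeter at most $K\sqrt n$ and with marks at deterministic positions.
\end{itemize}
\end{proposition}

We call $P$ a \emph{test polygon}. We always sample it independently of $\sigma_n$ and of the clocks, given $M_n$.

\begin{proof}
Let $o$ be the center of the frame and let $A$ be the annulus $\{6<\|x\|_\infty<7\}$. With positive probability, $\Gab$ has a loop in $A$ which winds around $o$, and all its loops winding around $o$ lie in $(-7,7)^2$. This follows from the Russo--Seymour--Welsh estimates on the triangular lattice: ask for a white circuit in a smaller annulus, surrounded there by a black circuit which is connected to $\partial\Delta$. Almost surely $o$ lies on no loop, so the event passes to approximating ensembles. By (S2) we can fix $j$ such that, for large $n$, one of $j$ auxiliary critical percolations has this property with probability at least $1-\alpha/4$.

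Call a simple cycle of white vertices, of length at least $3$, \emph{maximal} if no other such cycle encloses it. In the percolation just found, the white vertices along the loop in $A$ contain a simple cycle around $o$. Every white cycle is enclosed by a loop, so the white cycles around $o$ lie in $(-7,7)^2$. Hence some maximal cycle $\cyc_*$ lies in $A$ and surrounds $o$.

Let $\mathcal C$ be the list of the maximal cycles of the $j$ percolations. For $\cyc\in\mathcal C$, let $m_\cyc$ be its length and let $P_\cyc$ be the polygon that it encloses, rooted at a uniform boundary edge. Whether a cycle is maximal depends only on the map and the colors on it and outside it. So for every $f\ge0$,
\begin{equation}\label{eq:palm}
\E\sum_{\cyc\in\mathcal C}f(P_\cyc)=\E\sum_{\cyc\in\mathcal C}\E_{\Bol(m_\cyc)}[f].
\end{equation}
Two maximal cycles of one percolation have disjoint interiors, since otherwise the outer boundary of their union would enclose both. By \eqref{eq:volume} and \eqref{eq:palm},
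\begin{equation}\label{eq:squares}
\E\sum_{\cyc\in\mathcal C}m_\cyc^2\le Cj\,\E|M_n|\le Cjn.
\end{equation}

The cycle $\cyc_*$ encloses a fixed open set. So by (S1) there is $c_0>0$ such that $|P_{\cyc_*}|\ge c_0n$ outside an event of probability $\alpha/4$. By \eqref{eq:volume}, \eqref{eq:palm} and \eqref{eq:squares}, the expected number of cycles with $m_\cyc\le c_1\sqrt n$ and $|P_\cyc|\ge c_0n$ is at most $Cjc_1c_0^{-3/2}$. The expected number with $m_\cyc\ge\sqrt n/c_1$ is at most $Cjc_1^2$. We fix $c_1$ so that these two bounds add up to at most $\alpha/4$. Let $\mathcal C'$ consist of the cycles of $\mathcal C$ with length in $[c_1\sqrt n,\sqrt n/c_1]$. Then $\E[\#\mathcal C']\le Cj/c_1^2$, and $\cyc_*\in\mathcal C'$ with probability at least $1-3\alpha/4$.

It remains to choose the marks. Extend the lines $x_1=\pm5$ and $x_2=\pm5$ from the central square until they first hit $\cyc_*$. These four crosscuts divide $P_{\cyc_*}$ like a $3\times3$ grid. Each corner piece meets $\cyc_*$ in an arc whose diameter is at least $1$ in the coordinates of the frame. On each cycle of $\mathcal C'$, place $k$ nearly equally spaced edges, starting from the root. By (S5), \eqref{eq:palm} and (S1), the arcs between these edges all have small Euclidean diameter with high probability when $k$ is large. So we can fix $k$ such that, outside an event of probability $\alpha/4$, each corner arc of $\cyc_*$ contains one of these edges. We mark one in each corner arc. This defines $P$ and $G$.

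A crossing of $P$ from left to right lies in $(-7,7)^2$ and meets both vertical crosscuts. Since the mesh tends to $0$, it still crosses $[-3,3]\times[-7,7]$ after its two end edges are removed. The same holds in the other direction, which proves (i). For (ii), bound $f(P)\1_G$ by a sum over $\mathcal C'$ and over the at most $k^4$ choices of marks, and apply \eqref{eq:palm}.
\end{proof}

\subsection{Flipping finitely many vertices}

In this subsection and the next one, we fix $q$ and $t$ and drop the indices $n$ and $q$. Thus $\sigma$ is the initial coloring, and $\sigma(t)$ is the coloring at time $t$. Let $X$ be the set of vertices whose clock rings during $[0,t]$. Then $(\sigma(t),X)$ is a $tn^{-1/4}$-perturbed percolation. Let $\cD$ consist of the map, the clocks with their marks, and any test polygons in use. Given $\cD$, the coloring $\sigma$ is uniform.

A sequence of sets $B_n$ is \emph{negligible} if $\P[(\cD,\sigma)\in B_n]\to0$. A random coloring $\sigma'$ is \emph{typical} if $\P[(\cD,\sigma')\in B_n]\to0$ for every negligible sequence. This is contiguity in the sense of Le Cam. In particular, a statistic which is tight for $(\cD,\sigma)$ is also tight for $(\cD,\sigma')$.

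We say that random variables $Y_n\in[0,\infty]$ \emph{stay positive} if $\lim_{r\to0}\limsup_n\P[Y_n<r]=0$. A random set $F\subset X$ is \emph{macroscopic for $\sigma'$} if $\min_{v\in F}\imp(v,\sigma')$ stays positive. Random sets may depend on any variable of the probability space. All of these notions may be restricted to a subsequence.

\begin{lemma}\label{lem:typical}
Let $\sigma'$ be typical and let $F'\subset F\subset X$ be random sets.
\begin{itemize}\itemsep0pt
\item[(i)] $F$ is macroscopic for $\sigma'$ if and only if $\min_{v\in F}\sig(v,\sigma')$ stays positive.
\item[(ii)] If $F$ is macroscopic for $\sigma'$, then $(\sigma')^{F'}$ is typical, and $F$ is macroscopic for $(\sigma')^{F'}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We claim that for all $r,\eps>0$, the two variables
\begin{equation}\label{eq:equiv}
\min\{\imp(v,\sigma):\sig(v,\sigma)\ge\eps\},\qquad \min\{\sig(v,\sigma):\imp(v,\sigma)\ge r\}
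\end{equation}
have positive lower limits almost surely in our coupling. Then they stay positive for $\sigma'$ as well, and (i) follows.

If $\imp(v,\sigma)<r$, at most two regions at $v$ have a boundary which leaves $B(v,r)$. Hence $\sig(v,\sigma)\le\mu_n(B(v,r))$. Since $\mub$ has no atoms, this proves the claim for the first variable. For the second, take vertices $v_n$ of importance at least $r$ and pass to a subsequence along which they converge. By Lemma~\ref{lem:flip}(i) and non-degeneracy, three loops of $\Gamma(\sigma)\triangle\Gamma(\sigma^{v_n})$ eventually enclose fixed balls. These balls have positive $\mub$-mass.

(ii) For rational $\eps$, the set $X\cap\cP_\eps(\sigma)$ converges to a Poisson process with finite, non-atomic intensity. So its cardinality is tight, and the smallest distance between two of its points stays positive. The same holds for $X\cap\cP_\eps(\sigma')$, and hence for $F$ by (i). By \eqref{eq:local}, $F$ remains macroscopic when any subset of it is flipped.

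Since $\#F$ is tight, it now suffices to show that flipping one macroscopic vertex of $X$ preserves typicality. By (i), this reduces to the following claim. If $B_n$ is negligible, then so is
\[
B_n'=\{(\cD,\sigma):\ (\cD,\sigma^v)\in B_n\text{ for some }v\in X\cap\cP_\eps(\sigma)\}.
\]
Write $Y(\sigma)=X\cap\cP_\eps(\sigma)$. The map $\sigma\mapsto\sigma^v$ preserves the conditional law given $\cD$, and it preserves the event $\{v\in Y(\sigma)\}$. Therefore
\[
\E\sum_{v\in Y(\sigma)}\1\{(\cD,\sigma^v)\in B_n,\ \#Y(\sigma^v)\le k\}
=\E\big[\#Y(\sigma);\ B_n,\ \#Y(\sigma)\le k\big]\le k\,\P[B_n]\to0.
\]
On the other hand, let $v_n$ be as in (S4). Given $(M_n,\sigma,v_n)$, let $Z_n$ be binomial with parameters $\#\cP_\eps(\sigma^{v_n})$ and $tn^{-1/4}$, and set $Z_n=0$ if $\cP_\eps(\sigma)=\emptyset$. Since $X$ is independent of $\sigma$ given the map, we have for every $K$
\[
\P[\exists\,v\in Y(\sigma):\#Y(\sigma^v)>k]\le\P[\#\cP_\eps(\sigma)>Kn^{1/4}]+Kt\,\P[Z_n\ge k].
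\]
The variables $Z_n$ are tight by (S4). The claim follows by letting $n$, then $k$, then $K$ tend to infinity.
\end{proof}

\subsection{Stability}

For $F\subset X$, let $\sigma(t;F)$ be the coloring equal to $\sigma(t)$ on $F$ and to $\sigma$ elsewhere.

\begin{proposition}\label{prop:stability}
Every subsequence has a further subsequence along which the following holds. For each $\zeta>0$ there is a rational $\eps>0$ such that, for every $F\subset X$ which is macroscopic for $\sigma$,
\[
\limsup_n\P\big[F\supset X\cap\cP_\eps(\sigma),\ \dH(\sigma(t),\sigma(t;F))\ge\zeta\big]\le\zeta.
\]
\end{proposition}

\begin{proof}
Fix a frame and $\alpha>0$. We will find a subsequence and an $\eps$ such that, for every macroscopic $F$,
\begin{equation}\label{eq:goal}
\limsup_n\P\big[F\supset X\cap\cP_\eps(\sigma),\ \sigma(t)\text{ and }\sigma(t;F)\text{ conflict}\big]\le3\alpha.
\end{equation}
This bound remains true when $\eps$ is decreased. So Lemma~\ref{lem:frames} and a diagonal argument will complete the proof.

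\smallskip\noindent\emph{Step 1: choice of $\eps$.}
Take $P$ and $G$ from Proposition~\ref{prop:test}. On $G$, let $S$ be the certificate of $(\sigma(t),X)$ in $P$. By Propositions~\ref{prop:cert} and~\ref{prop:test}(ii), $\E[\#S;G]$ is bounded in $n$. Fix $k$ such that $G'=G\cap\{\#S\le k\}$ has probability at least $1-2\alpha$, and set $S=\emptyset$ outside $G'$.

List the numbers $\min(\sig(v,\sigma),1)$ for $v\in S$, completed by zeros, as a vector in $[0,1]^k$. Pass to a subsequence along which this vector converges in law. Choose a rational $\eps\in(0,1)$ such that, with probability at least $1-\alpha$, the limit has no coordinate in $(0,\eps]$. Then
\begin{equation}\label{eq:gap}
\limsup_n\P[\exists\,v\in S:\ \eps'\le\sig(v,\sigma)\le\eps]\le\alpha\qquad\text{for every }\eps'>0.
\end{equation}

\smallskip\noindent\emph{Step 2: pruning the certificate.}
Let $F$ be macroscopic for $\sigma$ and set $\sigma'=\sigma(t;F)$. By Lemma~\ref{lem:typical}, $\sigma'$ is typical and $F$ is macroscopic for $\sigma'$. Start with the set $R=\{v\in S:\sigma'(v)\ne\sigma(t)(v)\}$, which is disjoint from $F$. The coloring $(\sigma')^R$ agrees with $\sigma(t)$ on $S$ and outside $X$. So on $G'$ these two colorings have the same outcome in $P$. By Proposition~\ref{prop:test}(i), they are both in $\sW_3$ or both in $\sB_3$.

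Fix a small $r>0$. As long as some $v\in R$ has $\imp(v,(\sigma')^R)<r$, remove one such vertex from $R$. There are at most $k$ removals, and Lemma~\ref{lem:reroute} applies to each of them. If $r$ is small enough, depending only on $k$ and on the frame, then the final set $R\subset S\setminus F$ has the following properties for large $n$.
\begin{itemize}\itemsep0pt
\item[(a)] On $G'$, the colorings $\sigma(t)$ and $(\sigma')^R$ are both in $\sW_2$ or both in $\sB_2$.
\item[(b)] Every $v\in R$ has $\imp(v,(\sigma')^R)\ge r$.
\end{itemize}

\smallskip\noindent\emph{Step 3: the pruned set is empty.}
The key point is that $\sigma(t)$, and hence $S$, is a function of $\cD$ and of the colors of $\sigma$ \emph{outside} $X$. Enumerate $S$ using an order on the vertices determined by the map. For $J\subset\{1,\dots,k\}$, let $\theta_J$ be the transformation of $(\cD,\sigma)$ which flips the elements of $S$ with index in $J$. Since $S\subset X$, this transformation does not change $S$, and it preserves the law of $(\cD,\sigma)$. So if $B_n$ is negligible, then $\bigcup_J\theta_J^{-1}(B_n)$ is negligible too. The colorings $\sigma'$ and $\sigma$ agree outside $X$, so $(\cD,(\sigma')^R)=\theta_J(\cD,\sigma')$ for some $J$. It follows that $(\sigma')^R$ is typical.

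We now apply Lemma~\ref{lem:typical}(ii) twice. By (b), $R$ is macroscopic for the typical coloring $(\sigma')^R$. Flipping $R$ back shows that $R$ is macroscopic for $\sigma'$. Thus $F\cup R$ is macroscopic for the typical coloring $\sigma'$. Since $\sigma$ is obtained from $\sigma'$ by flipping a subset of $F$, the set $F\cup R$ is macroscopic for $\sigma$. By Lemma~\ref{lem:typical}(i), $\min_{v\in R}\sig(v,\sigma)$ stays positive.

If $F\supset X\cap\cP_\eps(\sigma)$, then every $v\in R$ has $\sig(v,\sigma)<\eps$. Letting $\eps'\to0$ in \eqref{eq:gap}, we get
\[
\limsup_n\P[F\supset X\cap\cP_\eps(\sigma),\ R\ne\emptyset]\le\alpha.
\]
By (a), there is no conflict between $\sigma(t)$ and $\sigma'$ on $G'\cap\{R=\emptyset\}$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Tightness}

\begin{proposition}\label{prop:tight}
The processes $\omega^q_n$ are tight for the Skorokhod topology. Moreover, for all $\zeta,T>0$,
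\begin{equation}\label{eq:cont}
\lim_{\eta\to0}\ \limsup_n\ \sup_{s\le T}\ \P\Big[\sup_{s\le s'\le s+\eta}\dH(\omega^q_n(s),\omega^q_n(s'))>\zeta\Big]=0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\zeta,T,\alpha>0$. Take a test polygon for each frame of Lemma~\ref{lem:frames}, in such a way that all of them are defined on an event $G$ of probability at least $1-\alpha$. Let $J$ be the set of times at which the outcome changes in one of these polygons. By Proposition~\ref{prop:test}(i), the oscillation of $\omega_n^q$ between consecutive times of $J$ is at most $\zeta$ on $G$.

Let $V(\sigma)$ be the set of vertices whose flip changes one of the outcomes of $\sigma$. By Propositions~\ref{prop:cert} and~\ref{prop:test}(ii), there is a constant $K$ such that $\E[(\#V(\sigma(s)))^2;G]\le K^2n^{1/2}$ for all $s\le T+1$ and all large $n$. Each vertex changes color at rate at most $n^{-1/4}$. Hence, for $s\le T$ and $\eta\le1$,
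\begin{equation}\label{eq:one}
\P[G,\ J\cap(s,s+\eta]\ne\emptyset]\le K\eta.
\end{equation}
This proves \eqref{eq:cont}.

Condition on the map and the test polygons. Let $\phi(\sigma)$ be the probability that an outcome changes within time $\eta$ when the dynamics starts from $\sigma$. Consider the number of times in $J\cap[0,T]$ which are followed within time $\eta$ by another time of $J$. By the Markov property, its expectation on $G$ is at most
\[
n^{-1/4}\int_0^T\E\Big[\1_G\sum_{v\in V(\sigma(s))}\phi(\sigma(s)^v)\Big]ds
\ \le\ 2n^{-1/4}\int_0^T\E\big[\1_G\,\#V(\sigma(s))\,\phi(\sigma(s))\big]ds .
\]
Here we used that flipping $v$ preserves the event $\{v\in V(\sigma(s))\}$, and that for large $n$ it changes the probability of a coloring by a factor of at most $2$. By the Cauchy--Schwarz inequality, $\phi^2\le\phi$ and \eqref{eq:one}, the right side is at most $2TK\sqrt{K\eta}$.

Thus for small $\eta$, with probability at least $1-2\alpha$, the event $G$ holds and the times of $J\cap[0,T]$ are more than $\eta$ away from each other and from $0$ and $T$. Since $\HH$ is compact, this is the usual criterion for tightness \cite[Chapter 3]{Bil}.
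\end{proof}

\subsection{Proof of Theorem~\ref{thm:precise}}

(i) and (ii). Fix $t$ and let $F\subset\Pi(t)$ be a random finite set. Let $F_n\subset X$ be the set of vertices whose rings approximate the atoms of $F$ in our coupling. Their significances are bounded below, and hence so are their importances, by the claim concerning \eqref{eq:equiv}. So $F_n$ is macroscopic for $\sigma_n$. For large $n$, each vertex of $F_n$ rings exactly once during $[0,t]$. Lemmas~\ref{lem:flip} and~\ref{lem:Psi} now give
\[
\omega(\sigma^q_n(t;F_n))\to\Psi(\Gab^q(t;F))\qquad\text{almost surely}.
\]
Moreover, if $F\supset\Pi_\eps(t)$, then $F_n\supset X\cap\cP_\eps(\sigma_n)$ for large $n$. Consider a subsequence given by Proposition~\ref{prop:stability}. Along it, for each $\zeta$ there is an $\eps$ such that, for all $F$,
\begin{equation}\label{eq:approx}
\limsup_n\P\big[F\supset\Pi_\eps(t),\ \dH\big(\omega_n^q(t),\Psi(\Gab^q(t;F))\big)\ge2\zeta\big]\le\zeta.
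\end{equation}
Applying this to two sets $F$ and $F'$ gives a statement about the continuum alone:
\[
\P\big[F\cap F'\supset\Pi_\eps(t),\ \dH\big(\Psi(\Gab^q(t;F)),\Psi(\Gab^q(t;F'))\big)\ge4\zeta\big]\le2\zeta.
\]
This proves (i). Then \eqref{eq:approx} shows that $\omega_n^q(t)\to\omb^q(t)$ in probability along the subsequence. Every subsequence contains one of this kind, so the whole sequence converges.

By \eqref{eq:cont}, the process $\omb^q$ is continuous in probability. By Proposition~\ref{prop:tight}, the tuple $(\omega_n^q,\gff,\Gab,\Pi)$ has subsequential limits in law. The first coordinate of such a limit is c\`adl\`ag, and it agrees almost surely with $\omb^q(t)$ for all but countably many $t$. By continuity in probability, this holds for every $t$. So it is the c\`adl\`ag version of $\omb^q$. As this is a function of $(\gff,\Gab,\Pi)$, the convergence holds in probability.

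(iii) Part (ii) applies to the dynamics started from each $\sigma_{n,i}$. Average $f$ over the first $k$ of these. In $L^2$, this average is within $\|f\|_\infty/\sqrt k$ of $\E[f(\omega^q_n)\mid M_n]$. As $n\to\infty$ it converges to the corresponding continuum average, which is within the same distance of $\E[f(\omb^q)\mid\gff]$. Now let $k\to\infty$.

(iv) The coloring $\sigma_n^{1/2}(t)$ is a critical percolation on $M_n$. By Theorem~\ref{thm:static}, its loops and observables are tight. Consider a subsequential limit in law, taken jointly with $(\gff,\Gab,\Pi)$. It has the form $(\Gab',\cO(\gff',\Gab'))$, where $(\gff',\Gab')$ has the law of $(\gff,\Gab)$. The fields $\gff'$ and $\gff$ have the same area measure, so they are equal. By Lemma~\ref{lem:Psi} and (ii), we have $\Psi(\Gab')=\omb^{1/2}(t)$. A $\CLE_6$ is determined by its quad-crossing configuration, so $\Gab'$ is a fixed function of $\omb^{1/2}(t)$, which we denote by $\Gab(t)$. The limit is thus unique and is a function of $(\gff,\Gab,\Pi)$. Hence the convergence holds in probability. \qed

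\subsection{Identification of the limit, and proof of Corollary~\ref{cor:window}}\label{sec:identify}

By \cite{HS}, the measure $\nub$ is a constant multiple of the chaos $e^{\gff/\sqrt6}$ over the Euclidean pivotal measure of \cite{GPS13}. This is the intensity which drives the processes of \cite[Theorem 1.3 and Corollary 1.6]{GHSS}; see \cite[Section 6]{HS} for the case of the field $\gff$.

Following \cite{GPS18}, those processes are constructed as the limits, as $\rho\to0$, of processes with a Euclidean cutoff. At time $t$, the cutoff process uses only the finite set $F_\rho$ of atoms whose location has four arms to a distance of order $\rho$ at time $0$. It is the scaling limit of percolation on the triangular lattice, updated at sites which have the same four-arm property and converge to these atoms. Lemmas~\ref{lem:flip} and~\ref{lem:Psi} are deterministic, so they also apply to the lattice. They show that the cutoff process equals $\Psi(\Gab^q(t;F_\rho))$. The sets $F_\rho$ exhaust $\Pi(t)$. By Theorem~\ref{thm:precise}(i), the processes of \cite{GHSS} are therefore $\omb^{1/2}$ and $(\omb^0,\omb^1)$, up to a constant time change.

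In particular the stationary process $\omb^{1/2}$ is mixing \cite[Theorem 1.4]{GHSS}: for every bounded measurable $f$, the covariance of $f(\omb^{1/2}(0))$ and $f(\omb^{1/2}(t))$ tends to $0$ as $t\to\infty$.

\begin{proof}[Proof of Corollary~\ref{cor:window}]
(i) The case $t_n\to0$ follows from \eqref{eq:cont}. For continuous functions $f,f'$ on $\HH$, let $c_{n,t}(f,f')$ be the covariance of $f(\omega_n^{1/2}(0))$ and $f'(\omega_n^{1/2}(t))$. By reversibility, $c_{n,t}$ is a non-negative symmetric form, and $c_{n,t}(f,f)$ decreases in $t$. If $t_n\to\infty$, we get $\limsup_nc_{n,t_n}(f,f)\le\lim_nc_{n,t}(f,f)$ for every $t$. By Theorem~\ref{thm:precise} and mixing, the right side tends to $0$ as $t\to\infty$. The Cauchy--Schwarz inequality then gives $c_{n,t_n}(f,f')\to0$.

(ii) In $\sigma_n^1(t)$, each vertex is white with probability $1-\frac12\exp(-tn^{-1/4})$, and symmetrically for $\sigma_n^0(t)$. For finite $\lambda$, the claim therefore follows from Theorem~\ref{thm:precise}(ii) and \eqref{eq:cont}.

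Let $\lambda=\infty$, and let $U$ be a non-empty open set of quads. The event $\{\omega\cap U\ne\emptyset\}$ is open and increasing, and it has positive probability for $\Psi(\Gab)$. By mixing, it holds almost surely for $\omb^{1/2}(s)$ at some integer time $s$. A vertex which is white in $\sigma_n^{1/2}(s)$ for some $s\le t$ is also white in $\sigma_n^1(t)$. Hence
\[
\lim_{t\to\infty}\liminf_n\P[\omega_n^1(t)\cap U\neq\emptyset]=1,
\]
and we conclude by monotonicity in $p$. For $\lambda=-\infty$, we argue in the same way with $\sigma_n^0$ and the open decreasing events $\{Q\notin\omega\}$.
\end{proof}

\appendix

\section{Drawing the Cardy embedding without crossings}\label{app}

We view $M_n$, with its inner faces, as a closed topological disk. We extend $\Cdy_n$ affinely to each face. The next lemma is in the spirit of Whyburn's regular convergence \cite{Why}.

\begin{lemma}\label{lem:drawing}
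There are homeomorphisms $\psi_n:M_n\to\overline\Delta$, depending only on the marked map, such that $\|\psi_n-\Cdy_n\|_\infty\to0$ in probability.
\end{lemma}

\begin{proof}
For each marked map, choose a homeomorphism which minimizes this distance up to $1/n$. It then suffices to construct suitable homeomorphisms on the event that (S1) holds. We identify $\overline\Delta$ with $[0,1]^2$.

By (S1), the images of the faces have vanishing diameters and the images of the vertices become dense. Moreover, two vertices with close images are joined by a geodesic with a small image. By concatenating geodesics, we can \emph{lift} any path in the square to paths in $M_n$ whose images converge to it uniformly. The endpoints of the lifts may be prescribed, provided that their images converge to the endpoints of the path.

Fix $j\ge3$ and consider the $j\times j$ grid in the square. Lift each inner grid line to a path with both endpoints on the boundary. Erase its loops and trim its ends, so that it becomes a crosscut. Since the grid line is simple, the images still converge to it modulo parametrization. For large $n$, parallel crosscuts are disjoint. A horizontal and a vertical crosscut must meet, and they do so only at points whose images are close to the corresponding grid vertex.

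Between its first and last meeting with a horizontal crosscut, reroute each vertical crosscut so that it runs alongside the horizontal one and crosses it exactly once. Erase any loops that this creates. Together with the boundary, the crosscuts now form a copy of the grid in $M_n$. By the Schoenflies theorem, there is a homeomorphism $\psi_n$ mapping each face of this copy onto the corresponding closed grid square $D$.

Suppose that points of $\psi_n^{-1}(D)$ have Cardy images converging to some $z\notin D$. Join $z$ to a corner of $[0,1]^2$ by a path which avoids $D$. Its lift leads out of $\psi_n^{-1}(D)$ without meeting the boundary of this set, which is impossible. Hence $\limsup\|\psi_n-\Cdy_n\|_\infty\le\sqrt2/j$. We conclude by letting $j\to\infty$.
\end{proof}

\end{document}
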